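\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Characters of Kleinian groups and HNN extensions}
\author{Claude}
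\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of traces of a finitely generated non-elementary Kleinian group is the Poulsen simplex if and only if its commutator subgroup is not finitely generated. In that case, faithful non-amenable representations generating full II$_1$ factors are dense in the Wasserstein topology. This extends and strengthens a theorem of Gao, Ioana and Vigdorovich on surface groups, and implies that the trace simplex of a hyperbolic knot group detects whether the knot is fibered. The density statement holds for a large class of HNN extensions, which includes fundamental groups of closed hyperbolic manifolds in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group with a finite generating set $S$. A \emph{tracial representation} of $\Gamma$ is a homomorphism $\pi:\Gamma\to\cU(M)$ into the unitary group of a tracial von Neumann algebra $(M,\tau)$. The functions $\tau\circ\pi$ are the \emph{traces} of $\Gamma$, and they form a metrizable Choquet simplex $\Tr(\Gamma)$ under pointwise convergence. Its extreme points, the \emph{characters}, come from those $\pi$ for which $\pi(\Gamma)''$ is a factor. Up to affine homeomorphism there is just one non-trivial metrizable simplex with dense extreme points, the \emph{Poulsen simplex} \cite{LOS}.

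Orovitz, Slutsky and Vigdorovich \cite{OSV} proved that non-abelian free groups have a Poulsen trace simplex, and Ioana, Spaas and Vigdorovich \cite{ISV} determined which free products do. At the other extreme, the characters of a Kazhdan group form a closed set \cite{LSV}. Recently, Gao, Ioana and Vigdorovich \cite[Theorem 1.1]{GIV} showed that for free groups and for closed orientable surface groups of genus at least $2$, factorial non-amenable tracial representations are dense in the Wasserstein topology. They also raised the problem of understanding hyperbolic manifolds of dimension greater than $2$.

In this paper we decide when the trace simplex is Poulsen for all hyperbolic manifolds and orbifolds of dimension at most $3$ with finitely generated non-elementary fundamental group. Our approximating representations have the following property.

\begin{definition*}
A tracial representation $\pi:\Gamma\to\cU(M)$ is \emph{expanding} if it is injective, it is non-amenable in the sense of Bekka \cite{Bekka}, and for some $\kappa>0$,
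\begin{equation}\label{eq:gap}
\|x-\tau(x)1\|_2\leq\kappa\sum_{g\in S}\|\pi(g)x-x\pi(g)\|_2\qquad\text{for all }x\in M.
\end{equation}
\end{definition*}

If $\pi$ is expanding, then $\pi(\Gamma)''$ is a II$_1$ factor which is \emph{full}, that is, does not have property Gamma.

\begin{theorem}\label{thm:kleinian}
Let $\Gamma$ be a finitely generated, non-elementary, discrete group of isometries of $\bH^2$ or $\bH^3$. The following are equivalent:
\begin{enumerate}
\item $\Tr(\Gamma)$ is the Poulsen simplex.
\item $[\Gamma,\Gamma]$ is not finitely generated, and $\Gamma$ has no non-trivial finite normal subgroup.
\item The expanding representations are dense among all tracial representations of $\Gamma$ in the Wasserstein topology.
\end{enumerate}
\end{theorem}

The condition on finite normal subgroups is automatic for lattices and for non-elementary subgroups of $\mathrm{PSL}_2(\C)$. In dimension $2$, condition (2) just says that the first Betti number $b_1(\Gamma)$ is positive. Hence Theorem \ref{thm:kleinian} contains \cite[Theorem 1.1]{GIV}, with factoriality improved to \eqref{eq:gap}, and it also covers non-orientable surfaces and $2$-orbifolds. In dimension $3$ it reads as follows.

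\begin{corollary}\label{cor:3mfd}
Let $W$ be an orientable hyperbolic $3$-manifold of finite volume. Then $\Tr(\pi_1W)$ is the Poulsen simplex if and only if either $b_1(W)\geq2$, or $b_1(W)=1$ and $W$ does not fiber over the circle. In particular, a hyperbolic knot is fibered if and only if the trace simplex of its group is not Poulsen.
\end{corollary}

Both directions of Theorem \ref{thm:kleinian} come from general results. The positive one concerns HNN extensions.

\begin{definition*}
A subgroup $C\leq\Gamma$ is \emph{erasable} if there are a subgroup $K\leq\Gamma$, whose normalizer has finite index, and an element $g\in\Gamma$ such that
\[
[C:C\cap K]<\infty\qquad\text{and}\qquad gCg^{-1}\cap K=\{1\}.
\]
\end{definition*}

In topological terms, some quotient of the fundamental group of a finite cover kills one lift of $C$ and leaves another lift intact.

\begin{theorem}\label{thm:hnn}
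Let $\Gamma$ be a finitely generated group which splits as an HNN extension over an erasable subgroup. The following are equivalent:
\begin{enumerate}
\item $\Tr(\Gamma)$ is the Poulsen simplex.
\item $\Gamma\not\cong\Z$, and $\Gamma$ has no non-trivial finite normal subgroup.
\item For every tracial representation $\pi:\Gamma\to\cU(M)$ and every $\eps>0$, there are a tracial von Neumann algebra $\widetilde M\supset M$ and an expanding representation $\widetilde\pi:\Gamma\to\cU(\widetilde M)$ with $\|\widetilde\pi(g)-\pi(g)\|_2<\eps$ for all $g\in S$.
\end{enumerate}
\end{theorem}

Here the edge group may be non-amenable, and no free quotient is required. This allows applications in all dimensions.

\begin{corollary}\label{cor:higher}
Let $\Gamma\not\cong\Z$ be a finitely generated group without non-trivial finite normal subgroups, which splits as an HNN extension over $C$. The conditions of Theorem \ref{thm:hnn} hold if either
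\begin{enumerate}
\item[(a)] $\Gamma$ is residually finite and $C$ is hyperbolically embedded in $\Gamma$, or
\item[(b)] $\Gamma$ is hyperbolic and cocompactly cubulated, and $C$ is quasiconvex.
\end{enumerate}
In particular, they hold for the fundamental group of any closed hyperbolic $n$-manifold, $n\geq2$, which contains a closed, embedded, two-sided, non-separating totally geodesic hypersurface.
\end{corollary}

Such manifolds exist for every $n$ \cite{Millson}. The negative direction of Theorem \ref{thm:kleinian} rests on a homological obstruction.

\begin{theorem}\label{thm:obstruction}
Let $N$ be a finitely generated normal subgroup of a countable group $\Gamma$. Assume that the trivial module is not a composition factor of the $\Gamma$-module $H_1(N;\C)$. Then every character of $\Gamma$ in some neighborhood of the trivial character is identically $1$ on $N$. If $N\neq\{1\}$, then $\Tr(\Gamma)$ is not the Poulsen simplex.
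\end{theorem}

A group whose trivial character is isolated is said to have property (ET) \cite{OSV}. Taking $N=\Gamma$ shows that \emph{a finitely generated group has property \textup{(ET)} if and only if its abelianization is finite}; the ``only if'' part is clear. Thus, for finitely generated $N$, Theorem \ref{thm:obstruction} extends \cite[Proposition 7.9]{OSV}, where $N$ is assumed to have (ET). It also applies to complex hyperbolic lattices with $b_1=0$.

We now describe the proof of Theorem \ref{thm:hnn}. The argument of \cite{GIV} uses a free quotient to produce representations close to the trivial one, and uses that the edge group is cyclic to remove the center. Neither feature is available here. We keep two ideas of \cite{GIV}: tensoring with an almost trivial representation, and multiplying a generator by a unitary that commutes with an edge group, a form of bending \cite{JM}. We use the latter in two ways.

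The first perturbation attaches a large multiple of the trivial representation to $\ell^2(\Gamma/K)$, at the lift of $C$ which has been killed. The result $\rho$ is almost trivial. The surviving lift gives a small projection on which $C$ acts regularly, and whose translates control all of $\rho$. By Fell absorption, $C$ acts regularly on a corner of $\pi\otimes\rho$, whatever $\pi$ is.

The second perturbation freely attaches a small copy of the regular representation of $\Gamma$ to that corner. An almost central element must be almost scalar on this copy, by the relative commutant argument of \cite{IPP} combined with spectral gap as in \cite{Popa}. This information then spreads to the whole algebra. Linking large pieces through small ones is in the spirit of \cite{Bowen,OSV}. That finite covers can distinguish fibered from non-fibered classes is familiar from the work of Friedl and Vidussi \cite{FV}.

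We do not obtain a complete classification for real hyperbolic manifolds of dimension at least $4$, or for complex hyperbolic manifolds. It would be interesting to know whether the criterion of Theorem \ref{thm:kleinian} persists in the real case.

\section{Preliminaries}

Traces on von Neumann algebras are faithful normal tracial states, and unital inclusions preserve them. The \emph{Wasserstein distance} \cite{BV} between two tracial representations $\pi,\rho$ is the infimum of $(\sum_{g\in S}\|\pi(g)-\rho(g)\|_2^2)^{1/2}$ over their realizations in a common tracial von Neumann algebra. Convergence for this distance implies pointwise convergence of traces. Hence (3) implies (1) in both Theorem \ref{thm:kleinian} and Theorem \ref{thm:hnn}.

A tracial representation $\pi:\Gamma\to\cU(M)$ is \emph{amenable} if $\cB(L^2(M))$ has an $\Ad\pi(\Gamma)$-invariant state. This depends only on $\tau\circ\pi$. We write $\lambda:\Gamma\to\cU(L\Gamma)$ for the regular representation. If a countable group acts on a set $X$ with no invariant mean, then every bounded asymptotically invariant sequence in $\ell^2(X)$ tends to $0$. The group $\Gamma$ is \emph{inner amenable} if $\Gamma\setminus\{1\}$ has a conjugation-invariant mean.

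In this section and the next, $\Gamma$ is a finitely generated HNN extension
\[
\Gamma=\langle A,t\mid tct^{-1}=\theta(c),\ c\in C\rangle,
\]
where $C\leq A$ and $\theta:C\to A$ is an injective homomorphism. We define $\phi:\Gamma\to\Z$ by $\phi(A)=0$ and $\phi(t)=1$. If $\pi:\Gamma\to\cU(M)$ is a representation and $u\in\cU(M)$ commutes with $\pi(C)$, then
\[
a\mapsto\pi(a)\quad(a\in A),\qquad t\mapsto\pi(t)u
\]
defines a representation, the \emph{twist of $\pi$ by $u$}. As $\|u-1\|\to0$, the twists converge to $\pi$ pointwise in operator norm.

\begin{lemma}\label{lem:groups}
Assume that $C$ is erasable, that $\Gamma\not\cong\Z$, and that $\Gamma$ has no non-trivial finite normal subgroup. Put
\[
C'=\langle t^{-1}At,\,A\rangle,\qquad A'=\langle t^{-1}At,\,A,\,tAt^{-1}\rangle .
\]
Then:
\begin{enumerate}
\item $C\neq A\neq\theta(C)$.
\item $\Gamma$ is not inner amenable.
\item $\Gamma$ is an HNN extension of $A'$ over $C'$ with stable letter $t$, and $\Gamma/C'$ has no $A'$-invariant mean.
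\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ and $g$ witness that $C$ is erasable.

(1) Let $X$ be the finite set of conjugates of $K$. For $H\leq\Gamma$, let $X_H$ consist of those conjugates which contain a finite index subgroup of $H$. Then $X_H$ is $H$-invariant, $X_{\theta(C)}=tX_C$, and $X_A\subset X_C\cap tX_C$. If $A$ equals $C$ or $\theta(C)$, counting gives $X_A=X_C=tX_C$. This non-empty set is then $\Gamma$-invariant, so it equals $X$. Since $C\cap g^{-1}Kg=\{1\}$, the group $C$ is finite. Thus $A=C=\theta(C)$ is a finite normal subgroup, so $A=\{1\}$ and $\Gamma\cong\Z$, a contradiction.

(2) The group $C\cap gCg^{-1}$ meets $K$ both trivially and in a subgroup of finite index, so it is finite. An HNN extension with this property which satisfies (1) is acylindrically hyperbolic \cite[Corollary 2.3]{MO}. An acylindrically hyperbolic group with no non-trivial finite normal subgroup is not inner amenable \cite[Theorem 2.35]{DGO}.

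(3) The first assertion is the standard enlargement of the base of an HNN extension. Moreover,
\[
A'=C'*_{\theta(C)}tAt^{-1}=tC't^{-1}*_C\,t^{-1}At .
\]
By (1), the inclusions $\theta(C)<A<C'$ and $C<A<tC't^{-1}$ are strict, as are $\theta(C)<tAt^{-1}$ and $C<t^{-1}At$. So both decompositions have the form $A'=P*_DQ$ with $[P:D]\geq3$ and $[Q:D]\geq2$. The base edge cuts the tree of such an amalgam into two halves, of which one has three disjoint translates and the other has two. As $\frac13+\frac12<1$, there is no invariant mean on the vertices, hence none on $A'/P$.

Thus there is no $A'$-invariant mean on $A'/C'\sqcup A'/tC't^{-1}$. This is the set of edges at the base vertex in the Bass--Serre tree of the new HNN splitting, whose full edge set is $\Gamma/C'$. Sending each edge to the edge at the base vertex which points towards it is an $A'$-equivariant map. The assertion follows.
\end{proof}

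\section{Two perturbation methods}

Let $\rho:\Gamma\to\cU(M)$ be a tracial representation. A \emph{$\rho$-ideal} is a left ideal $\cI\subset M$, not assumed closed, such that $\cI\rho(g)\subset\cI$ for all $g\in\Gamma$. Note that $\cI$ is then invariant under $\Ad\rho(\Gamma)$.

\begin{definition}
Let $H\leq\Gamma$ and let $q\in M$ be a projection.
\begin{enumerate}
\item $q$ is \emph{sweeping} for $\rho$ if the only $\rho$-ideal containing $q$ is $M$.
\item $q$ is \emph{$H$-regular} for $\rho$ if it commutes with $\rho(H)$ and $\tau(q\rho(h))=0$ for all $h\in H\setminus\{1\}$.
\item $(\rho,q)$ is an \emph{$(H,\eps)$-seed} if $q$ is sweeping and $H$-regular, $\tau(q)<\eps$, and $\|\rho(g)-1\|_2<\eps$ for all $g\in S$.
\end{enumerate}
\end{definition}

\subsection{Perturbation I: absorbing the trivial representation}

\begin{proposition}\label{prop:seed}
If $C$ is erasable, then $(C,\eps)$-seeds exist for every $\eps>0$.
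\end{proposition}

\begin{proof}
Let $K$ witness erasability, and let $\Gamma_0$ be its normalizer. Put $X=\Gamma/\Gamma_0$ and $d=|X|$. For $x=\gamma\Gamma_0$ write $K_x=\gamma K\gamma^{-1}$. Let $\cR\subset\cB(\ell^2(\Gamma/K))$ be the commutant of the right action of $\Gamma_0/K$. Then $\cR\cong\bM_d(L(\Gamma_0/K))$, with trace
\[
\tau_\cR(y)=\frac1d\sum_{\gamma\Gamma_0\in X}\langle y\delta_{\gamma K},\delta_{\gamma K}\rangle .
\]
The quasi-regular representation $\sigma$ of $\Gamma$ takes values in $\cR$. The projections $q_x\in\cR$ onto $\ell^2(x/K)$, for $x\in X$, sum to $1$ and satisfy
\[
\sigma(g)q_x\sigma(g)^*=q_{gx},\qquad \tau_\cR(q_x\sigma(g))=\tfrac1d\,1_{K_x}(g).
\]
Let $O\subset X$ be the $C$-orbit of the trivial coset, and let $f\in\cR$ be the projection onto the $C$-fixed vectors in the range of $\sum_{x\in O}q_x$. Since the orbit $CK/K$ is finite, $f\neq0$. By erasability there is also a $C$-orbit $O'\subset X$ such that $C\cap K_x=\{1\}$ for all $x\in O'$.

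Let $(E_{ij})_{0\leq i,j\leq n}$ be the matrix units of $\bM_{n+1}(\C)$. In $\cR\otimes\bM_{n+1}(\C)$ consider the projections
\[
z=1\otimes E_{00},\qquad z'=f\otimes(1-E_{00}),
\]
and let $M$ be the corner with unit $z+z'$, with its normalized trace $\tau$. Then $\tau(z)=(1+n\tau_\cR(f))^{-1}$. Define
\[
\rho_0(g)=\sigma(g)\otimes E_{00}+z',\qquad p_x=q_x\otimes E_{00},\qquad q=\sum_{x\in O'}p_x .
\]
Let $w\in\bM_{n+1}(\C)$ be a unitary which is diagonal in the Fourier basis and has distinct eigenvalues. By the Vandermonde determinant, the zeroth rows of $1,w,\dots,w^n$ span $\C^{n+1}$. Since $\sigma(c)f=f\sigma(c)=f$ for $c\in C$, the unitary
\[
u=(1-f)\otimes E_{00}+f\otimes w\in M
\]
commutes with $\rho_0(C)$. Let $\rho$ be the twist of $\rho_0$ by $u$. Then $q$ is $C$-regular for $\rho$. Taking $n$ large and $w$ close to $1$, we get $\tau(q)<\eps$ and $\|\rho(g)-1\|_2<\eps$ for $g\in S$. It remains to show that a $\rho$-ideal $\cI$ containing $q$ contains $z$ and $z'$.

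Let $Y=\{x\in X:p_x\in\cI\}$. This set contains $O'$ and is $A$-invariant. For $x\notin O$ we have $up_x=p_x$, so $\rho(t)p_x\rho(t)^*=p_{tx}$. Therefore $t(Y\setminus O)=Y\setminus tO$, and since $Y$ is finite,
\[
|Y\cap O|=|Y\cap tO| .
\]
Now $O$ and $tO$ are orbits of the subgroups $C$ and $\theta(C)$ of $A$, so each of them is contained in $Y$ or disjoint from $Y$. By the last equality, the same alternative holds for both. Hence $tY=Y$, and so $Y=X$. This proves that $z\in\cI$.

It follows that $zu=\rho_0(t)^*z\rho(t)\in\cI$. Also $z'u=z'\rho(t)$. So for any $y\in\cI$,
\[
yu=y\,(zu)+(y-yz)\rho(t)\in\cI .
\]
In particular, $\cI$ contains $(f\otimes E_{00})u^k=f\otimes E_{00}w^k$ for all $k\geq0$. The matrices $E_{00}w^k$ generate $\bM_{n+1}(\C)$ as a left ideal. Thus $f\otimes\bM_{n+1}(\C)\subset\cI$, and $z'\in\cI$.
\end{proof}

\subsection{Perturbation II: grafting the regular representation}\label{sec:graft}

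Let $\pi_0:\Gamma\to\cU(M_0)$ be a representation into a tracial von Neumann algebra $(M_0,\tau_0)$. Let $p\in M_0$ be a sweeping $C$-regular projection, and put $\beta=\tau_0(p)>0$. Fix $m\in\{1,2\}$, and let $T\in\bM_m(\C)$ be the cyclic shift. Define
\[
M_1=M_0\oplus\big(L\Gamma\otimes\bM_m(\C)\big),\qquad
\Pi(g)=\pi_0(g)\oplus\big(\lambda(g)\otimes T^{\phi(g)}\big).
\]
We give the two summands weights $1/(1+m\beta)$ and $m\beta/(1+m\beta)$. Let $e_j=0\oplus(1\otimes E_{jj})$, with $j$ read modulo $m$; thus $e_1=e_0$ if $m=1$. Then $\tau(e_j)=\tau(p)$ and $\Pi(t)e_j=e_{j+1}\Pi(t)$.

Both $p$ and $e_0$ are $C$-regular for $\Pi$, so each of $\Pi(C)p$ and $\Pi(C)e_0$ generates a copy of $LC$. With $r=p+e_0$, we obtain a subalgebra
\[
D=\C(1-r)\oplus LC\oplus LC\subset M_1 .
\]
Embed $D$ diagonally into $M_2=\C(1-r)\oplus\bM_2(LC)$. Since $\tau(p)=\tau(e_0)$, the trace of $D$ extends to $M_2$, and we can form
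\[
\widetilde M=M_1*_DM_2 .
\]
Let $v\in M_2$ be the scalar matrix unit with $v^*v=e_0$ and $vv^*=p$. It commutes with $\Pi(C)$, and hence so do the unitaries
\[
u_s=(1-r)+(\cos s)\,r+(\sin s)(v-v^*),\qquad s\in\R .
\]
Let $\pi_s:\Gamma\to\cU(\widetilde M)$ be the twist of $\Pi$ by $u_s$, for $0<s<\pi/2$.

\begin{lemma}\label{lem:sweep}
The projection $e_1$ is sweeping for $\pi_s$.
\end{lemma}

\begin{proof}
Let $\cI$ be a $\pi_s$-ideal containing $e_1$. If $m=2$, then $u_se_1=e_1$, so $e_0=\pi_s(t)e_1\pi_s(t)^*$. Thus $e_0\in\cI$ for both values of $m$. Next,
\[
(\cos s)e_0-(\sin s)v^*=e_0u_s=\Pi(t)^*e_1\pi_s(t)\in\cI .
\]
Hence $\cI$ contains $v^*$, $p=vv^*$ and $v=ve_0$, and therefore also $u_s-1$ and $u_s^*-1$. It follows that $\cI u_s^{\pm1}\subset\cI$, so $\cI$ is a $\Pi$-ideal as well. Then $\cI\cap M_0$ is a $\pi_0$-ideal containing $p$, so it contains the unit of $M_0$. Since $\cI$ also contains every $e_j$, we get $1\in\cI$.
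\end{proof}

\subsubsection{Enlarging the edge group}
The case $m=2$ lets us pass to the group $C'=\langle t^{-1}At,A\rangle$.

\begin{proposition}\label{prop:enlarge}
If $C$ is erasable, then $(C',\eps)$-seeds exist for every $\eps>0$.
\end{proposition}

\begin{proof}
Apply the construction with $m=2$ to a $(C,\delta)$-seed $(\pi_0,p)$ given by Proposition \ref{prop:seed}. Since $\phi(C')=0$, the projection $e_1$ is $C'$-regular for $\Pi$. As $u_s^{\pm1}e_1=e_1$, for $a\in A$ we have
\[
\pi_s(t^{-1}at)e_1=u_s^*\,\Pi(t^{-1}at)\,u_se_1=\Pi(t^{-1}at)e_1 .
\]
Also $\pi_s=\Pi$ on $A$. Hence $\pi_s(g)e_1=\Pi(g)e_1=e_1\Pi(g)$ for all $g\in C'$. Taking adjoints, we see that $e_1$ commutes with $\pi_s(C')$, so it is $C'$-regular for $\pi_s$. It is sweeping by Lemma \ref{lem:sweep}. Finally, $\tau(e_1)<\delta$, and $\|\Pi(g)-1\|_2<\delta+2\sqrt{2\delta}$ for $g\in S$. So $(\pi_s,e_1)$ is a $(C',\eps)$-seed when $\delta$ and $s$ are small.
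\end{proof}

\subsubsection{Spectral gap}
Now take $m=1$ and write $e=e_0$, so that $eM_1=L\Gamma$.

\begin{proposition}\label{prop:expanding}
Assume that $\Gamma$ is not inner amenable and that $\Gamma/C$ has no $A$-invariant mean. Then $\pi_s$ is expanding for all but countably many $s\in(0,\pi/2)$.
\end{proposition}

\begin{proof}
Let $\cK\subset L^2(\widetilde M)$ be the closed span of the reduced words whose first letter lies in $M_2\ominus D$. It is invariant under left multiplication by $D$ and right multiplication by $M_1$. The span of $M_1\cK$ is dense in $L^2(\widetilde M)\ominus L^2(M_1)$, and by freeness,
\[
\langle x\xi,\eta\rangle=\langle E_D(x)\xi,\eta\rangle\qquad(x\in M_1,\ \xi,\eta\in\cK).
\]
View $\lambda(\gamma)$ as an element of $eM_1$. It belongs to $D$ if $\gamma\in C$, and $E_D(\lambda(\gamma))=0$ otherwise. Hence $\cK_{\gamma C}=\lambda(\gamma)\cK$ depends only on $\gamma C$, and we have an orthogonal decomposition
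\begin{equation}\label{eq:decomp}
eL^2(\widetilde M)=\ell^2(\Gamma)\oplus\bigoplus_{\gamma C\in\Gamma/C}\cK_{\gamma C}.
\end{equation}
For $a\in A$, right multiplication by $\pi_s(a)=\Pi(a)$ preserves each summand. Left multiplication preserves $\ell^2(\Gamma)$ and maps $\cK_{\gamma C}$ onto $\cK_{a\gamma C}$.

\emph{Inequality \eqref{eq:gap}.} Write $\xi_n\approx\eta_n$ if $\|\xi_n-\eta_n\|_2\to0$. If \eqref{eq:gap} fails, there are $\xi_n\in\widetilde M$ with $\|\xi_n\|_2=1$, $\tau(\xi_n)=0$, and $\pi_s(g)\xi_n\approx\xi_n\pi_s(g)$ for every $g\in\Gamma$. Decompose $e\xi_n=x_n+\sum_{\gamma C}\eta_{n,\gamma C}$ according to \eqref{eq:decomp}. Since $e$ commutes with $\pi_s(A)$, the sequence $e\xi_n$ is asymptotically $\Ad\pi_s(A)$-invariant. So the functions $\gamma C\mapsto\|\eta_{n,\gamma C}\|_2$ are asymptotically $A$-invariant in $\ell^2(\Gamma/C)$, and must tend to $0$. As $x_n=x_ne$, we get $e\xi_n\approx x_n\approx e\xi_ne$. Applying the same argument to $\xi_n^*$ gives $\xi_ne\approx e\xi_ne$. Consequently, for all $g\in\Gamma$,
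\[
e\pi_s(g)e\,x_n\approx e\pi_s(g)\xi_ne\approx e\xi_n\pi_s(g)e\approx x_n\,e\pi_s(g)e .
\]
Now $e\pi_s(a)e=\lambda(a)$ for $a\in A$, and $e\pi_s(t)e=(\cos s)\lambda(t)$. Thus $x_n\in\ell^2(\Gamma)$ is asymptotically invariant under conjugation by $\Gamma$. Since $\Gamma$ is not inner amenable, $x_n\approx c_ne$ for some scalars $c_n$.

Put $\zeta_n=\xi_n-c_n1$. These elements asymptotically commute with $\pi_s(\Gamma)$, so $\{y\in\widetilde M:y\zeta_n\approx0\}$ is a $\pi_s$-ideal. It contains $e$, hence it contains $1$ by Lemma \ref{lem:sweep}. This contradicts $\|\zeta_n\|_2\geq1$.

\emph{Non-amenability.} Suppose that $\Phi$ is an $\Ad\pi_s(\Gamma)$-invariant state on $\cB(L^2(\widetilde M))$. For $Z\subset\Gamma/C$, let $P_Z$ be the projection onto $\bigoplus_{\gamma C\in Z}(\ell^2(\gamma C)\oplus\cK_{\gamma C})$. Then $Z\mapsto\Phi(P_Z)$ is an $A$-invariant finitely additive measure of total mass $\Phi(e)$. Hence $\Phi(e)=0$. The $\pi_s$-ideal $\{y\in\widetilde M:\Phi(y^*y)=0\}$ therefore contains $e$, and so contains $1$, which is absurd.

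\emph{Injectivity.} For $g\neq1$, the function $s\mapsto\tau(e\pi_s(g))$ is given by a trigonometric polynomial whose value at $0$ is $\tau(e\Pi(g))=0$. So it takes the value $\tau(e)$ at only finitely many $s\in(0,\pi/2)$. For all other $s$ we have $\pi_s(g)\neq1$.
\end{proof}

\section{A homological obstruction}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Let $I\subset\C\Gamma$ be the augmentation ideal. Let $n_1,\dots,n_k$ generate $N$, and put $x_i=n_i-1$. Since $N$ is normal, $J=\sum_i\C\Gamma x_i$ is a two-sided ideal, namely the kernel of $\C\Gamma\to\C[\Gamma/N]$. Consider the right $\C\Gamma$-module $V=J/IJ$. Modulo $IJ$, for $n,n'\in N$ and $g\in\Gamma$ we have
\[
nn'-1\equiv(n-1)+(n'-1),\qquad g(n-1)\equiv n-1,\qquad (n-1)g\equiv g^{-1}ng-1 .
\]
So $V$ is a quotient of the module $H_1(N;\C)$. It is therefore finite-dimensional, with no trivial composition factor. The annihilator of each composition factor is a maximal ideal different from $I$, so it meets $1+I$. Multiplying such elements along a composition series, we obtain $a\in1+I$ with $Va=0$. Thus
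\begin{equation}\label{eq:intertwine}
x_ia=\sum_{j=1}^ky_{ij}x_j\qquad\text{for some }y_{ij}\in I.
\end{equation}
The set
\[
U=\Big\{\varphi\in\Tr(\Gamma):\ |\varphi(a)|^2>\sum_{i,j}\varphi(y_{ij}^*y_{ij})\Big\}
\]
is open and contains the trivial character $1_\Gamma$.

Let $\chi=\tau\circ\pi$ be a character which is not identically $1$ on $N$, with $M=\pi(\Gamma)''$. We claim that $\chi\notin U$. Let $X$ be the column $(\pi(x_i))_i$, let $Y=(\pi(y_{ij}))\in\bM_k(M)$, and put $h=X^*X\in M$. The kernel of $h$ is the space of $\pi(N)$-fixed vectors, which is $\pi(\Gamma)$-invariant. So the kernel projection is central in the factor $M$. It is not $1$, hence $h$ is injective.

Let $\tau_k$ be the trace on $\bM_k(M)$ given by the sum of the traces of the diagonal entries. For $\delta>0$, the element $Z_\delta=X(h+\delta)^{-1}X^*$ is a positive contraction, and $\tau_k(Z_\delta^2)\leq\tau_k(Z_\delta)\leq1$. By \eqref{eq:intertwine}, $X\pi(a)=YX$, so $h\pi(a)=X^*YX$. The Cauchy--Schwarz inequality gives
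\[
\big|\tau\big((h+\delta)^{-1}h\,\pi(a)\big)\big|^2=|\tau_k(YZ_\delta)|^2\leq\tau_k(Y^*Y)=\sum_{i,j}\chi(y_{ij}^*y_{ij}).
\]
Since $h$ is injective, the left side tends to $|\chi(a)|^2$ as $\delta\to0$. This proves the claim.

Finally, suppose that $N\neq\{1\}$. For small $\delta>0$, the trace $(1-\delta)1_\Gamma+\delta1_{\{1\}}$ lies in $U$ and is not identically $1$ on $N$. By the claim, it is not a limit of characters.
\end{proof}

\section{Concluding the proofs}

\subsection{The HNN extension case}

\begin{proof}[Proof of Theorem \ref{thm:hnn}]
We have already noted that (3) implies (1). Theorem \ref{thm:obstruction} applies to any finite normal subgroup, and the characters of $\Z$ form a closed set. So (1) implies (2).

Assume (2). By Lemma \ref{lem:groups} and Proposition \ref{prop:enlarge}, after replacing $(A,C)$ by $(A',C')$ we may assume that the hypotheses of Proposition \ref{prop:expanding} hold and that $(C,\delta)$-seeds exist for all $\delta>0$. Let $(\rho,q)$ be such a seed, in an algebra $M_\rho$. Given $\pi:\Gamma\to\cU(M)$, put
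\[
M_0=M\bar\otimes M_\rho,\qquad\pi_0=\pi\otimes\rho,\qquad p=1\otimes q .
\]
The projection $p$ is $C$-regular for $\pi_0$. Since $q$ is sweeping, we can write $1=\sum_iy_iq\rho(g_i)$, a finite sum with $y_i\in M_\rho$ and $g_i\in\Gamma$. Then
\[
1=\sum_i\big(\pi(g_i)^*\otimes y_i\big)\,p\,\pi_0(g_i),
\]
so $p$ is sweeping for $\pi_0$.

Apply the construction of Subsection \ref{sec:graft} with $m=1$. The map
\[
\iota:M\to\widetilde M,\qquad\iota(x)=x\otimes1+v^*(x\otimes q)v,
\]
is a unital trace-preserving embedding. For $g\in S$,
\[
\|\Pi(g)-\iota(\pi(g))\|_2\leq\|\rho(g)-1\|_2+2\tau(e)^{1/2}<\delta+2\sqrt\delta .
\]
By Proposition \ref{prop:expanding}, there are arbitrarily small $s>0$ for which $\pi_s$ is expanding. For $\delta$ and $s$ small enough, $\widetilde\pi=\pi_s$ satisfies (3).
\end{proof}

\subsection{The Kleinian group case}

A subgroup is a \emph{virtual retract} if it is a retract of a finite index subgroup containing it.

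\begin{lemma}\label{lem:retract}
Let $C\leq\Gamma$, let $G\leq\Gamma$ have finite index, and let $g\in G$. Put $C_1=C\cap G$ and $C_2=gC_1g^{-1}$. If $\langle C_1,C_2\rangle=C_1*C_2$ and this group is a virtual retract of $G$, then $C$ is erasable in $\Gamma$.
\end{lemma}

\begin{proof}
Let $G_0\to C_1*C_2$ be a retraction with $[G:G_0]<\infty$, and let $K$ be the kernel of its composition with the projection onto $C_2$. Then $G_0$ normalizes $K$, we have $C_1\leq K$, and $gCg^{-1}\cap K=C_2\cap K=\{1\}$.
\end{proof}

For the rest of this subsection, $\Gamma$ is as in Theorem \ref{thm:kleinian}. Since $\mathrm{Isom}(\bH^2)\subset\mathrm{Isom}(\bH^3)$, we may work in dimension $3$. We write $\Lambda H\subset\mathbb S^2$ for the limit set of a Kleinian group $H$. We use the following known results; see \cite{AFW} for a survey.

\begin{enumerate}
\item[(K1)] \emph{$\Gamma$ is finitely presented. It has a finite index subgroup $G$ isomorphic to a geometrically finite subgroup of a torsion-free lattice $\Delta<\mathrm{PSL}_2(\C)$, where $\Delta$ is the fundamental group of a compact special cube complex.}

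Indeed, by Selberg's lemma, Scott's core theorem and Thurston's hyperbolization theorem (see \cite{Kapovich}), a finite index subgroup of $\Gamma$ is finitely presented and isomorphic to a torsion-free geometrically finite Kleinian group. Such a group has a quasiconformal deformation contained in a lattice \cite{Brooks}, and lattices are virtually compact special \cite{Agol,Wise}. We identify $G$ with its image in $\Delta$.

\item[(K2)] \emph{A finitely generated subgroup $H\leq\Delta$ is geometrically finite or a virtual fiber} \cite{AgolTame,CG,Canary}. In the second case $\Lambda H=\mathbb S^2$, and there are finite index subgroups $H_0\leq H$ and $\Delta_0\leq\Delta$ with $H_0\lhd\Delta_0$ and $\Delta_0/H_0\cong\Z$.

\item[(K3)] \emph{Geometrically finite subgroups of $\Delta$ are virtual retracts}; see \cite{HW} and \cite[Theorem 1.3]{CDW}.

\item[(K4)] \emph{A geometrically finite subgroup of a non-elementary Kleinian group which has the same limit set has finite index} \cite{SS}.

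\item[(K5)] \emph{If $G$ is a lattice, the Thurston norm is a norm on $H^1(G;\R)$ whose unit ball is a rational polytope. A non-zero integral class is fibered if and only if its kernel is finitely generated, and then it lies in the cone over an open top-dimensional face} \cite{Stallings,Thurston}.
\end{enumerate}

\begin{lemma}\label{lem:limitset}
Let $\phi:\Gamma\to\Z$ be an epimorphism, and let $H\leq G\cap\ker\phi$ be finitely generated with $\Lambda H=\Lambda G$. Then $G$ is a lattice and $\ker\phi$ is finitely generated.
\end{lemma}

\begin{proof}
Since $[G:H]=\infty$, (K4) and (K2) show that $H$ is a virtual fiber. So $\Lambda G=\mathbb S^2$, and $[\Delta:G]<\infty$ by (K4). We may thus take $\Delta_0\leq G$ in (K2). The restriction of $\phi$ to $\Delta_0$ is non-zero and factors through $\Delta_0/H_0\cong\Z$. Hence the finitely generated group $H_0$ equals $\Delta_0\cap\ker\phi$, which has finite index in $\ker\phi$.
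\end{proof}

\begin{lemma}\label{lem:betti}
If every epimorphism $\Gamma\to\Z$ has finitely generated kernel, then $b_1(\Gamma)\leq1$ and $[\Gamma,\Gamma]$ is finitely generated.
\end{lemma}

\begin{proof}
Suppose that $b_1(\Gamma)\geq2$. For any epimorphism $\phi:\Gamma\to\Z$, the group $G\cap\ker\phi$ is finitely generated, infinite and normal in $G$, so its limit set is $\Lambda G$. By Lemma \ref{lem:limitset}, $G$ is a lattice. The image of $H^1(\Gamma;\R)$ in $H^1(G;\R)$ contains a rational plane, which meets the Thurston unit ball in a rational polygon. A vertex of this polygon cannot lie in an open top-dimensional face of the ball. But it is a multiple of the restriction of an epimorphism $\Gamma\to\Z$, and this restriction has finitely generated kernel. This contradicts (K5).

So $b_1(\Gamma)\leq1$. Then $[\Gamma,\Gamma]$ has finite index either in $\Gamma$ or in the kernel of an epimorphism onto $\Z$, and is finitely generated.
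\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kleinian}]
We know that (3) implies (1).

Assume (1). By Theorem \ref{thm:obstruction}, $\Gamma$ has no non-trivial finite normal subgroup. Suppose that $[\Gamma,\Gamma]$ is finitely generated. Then so is the kernel of every epimorphism onto $\Z$, and $b_1(\Gamma)\leq1$ by Lemma \ref{lem:betti}. If $b_1(\Gamma)=0$, put $N=\Gamma$. If $b_1(\Gamma)=1$, write $\Gamma=N\rtimes\Z$. In the latter case $H_1(\Gamma;\C)$ is the direct sum of $\C$ and the coinvariants of $H_1(N;\C)$, so $1$ is not an eigenvalue of the generator of $\Z$ on $H_1(N;\C)$. In both cases Theorem \ref{thm:obstruction} applies to $N\neq\{1\}$, contradicting (1). This proves (2).

Assume (2). By Lemma \ref{lem:betti}, there is an epimorphism $\phi:\Gamma\to\Z$ whose kernel is not finitely generated. As $\Gamma$ is finitely presented, it splits as an HNN extension over a finitely generated subgroup $C\leq\ker\phi$ \cite[Theorem A]{BS}. By Theorem \ref{thm:hnn}, it suffices to show that $C$ is erasable.

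Put $C_1=C\cap G$. By Lemma \ref{lem:limitset}, there is a point in $\Lambda G\setminus\Lambda C_1$. Since $C_1$ is torsion-free, this point has an open neighborhood $U_1$ with $cU_1\cap U_1=\emptyset$ for all $c\in C_1\setminus\{1\}$. Choose a loxodromic element of $G$ with both fixed points in $U_1$. A high power $g$ of it maps $\mathbb S^2\setminus U_1$ into $U_1$. Put $C_2=gC_1g^{-1}$ and $U_2=gU_1$. Then $U_1\cup U_2=\mathbb S^2$, so $U_1\cap U_2\neq\emptyset$ by connectedness.

Every non-trivial element of $C_i$ maps $U_i$ into $\mathbb S^2\setminus U_i\subset U_{3-i}$. Hence every non-empty reduced word in $C_1$ and $C_2$ moves the open set $U_1\cap U_2$ off itself. So $H=\langle C_1,C_2\rangle$ is the free product $C_1*C_2$, and $\Lambda H\neq\mathbb S^2$. By (K2) and (K3), $H$ is a virtual retract of $\Delta$, hence of $G$. Lemma \ref{lem:retract} shows that $C$ is erasable.
\end{proof}

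\begin{proof}[Proof of Corollary \ref{cor:3mfd}]
Let $\Gamma=\pi_1W$. By Lemma \ref{lem:betti}, $[\Gamma,\Gamma]$ is finitely generated exactly when $b_1(W)=0$, or $b_1(W)=1$ and the epimorphisms $\Gamma\to\Z$ have finitely generated kernel. By \cite{Stallings}, the last condition means that $W$ fibers. Now apply Theorem \ref{thm:kleinian}.
\end{proof}

\subsection{The higher-dimensional case}

\begin{proof}[Proof of Corollary \ref{cor:higher}]
We check that $C$ is erasable. Let $t$ and $\phi$ be as in Section 2.

(a) We use Sun's Cohen--Lyndon theorem \cite{Sun}. It gives a finite set $F\subset C\setminus\{1\}$ with the following property. If $N\lhd C$ is disjoint from $F$, then its normal closure $R$ in $\Gamma$ is the free product of the groups $\gamma N\gamma^{-1}$, where $\gamma$ runs over some left transversal of $CR$ in $\Gamma$. Choose a finite index normal subgroup $\Gamma_1\lhd\Gamma$ disjoint from $F$, and take $N=C\cap\Gamma_1$. Put
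\[
K=\langle gNg^{-1}:\ \phi(g)\text{ is even}\rangle\leq\Gamma_1 .
\]
This group contains $N$ and is normalized by $\phi^{-1}(2\Z)$. Since $\phi(CR)=0$, each $gNg^{-1}$ is conjugate in $R$ to a free factor $\gamma N\gamma^{-1}$ with $\phi(\gamma)=\phi(g)$. Hence $K$ is the normal closure in $R$ of the factors with $\phi(\gamma)$ even, and it meets all conjugates in $R$ of the other factors trivially. Therefore $tCt^{-1}\cap K=tNt^{-1}\cap K=\{1\}$.

(b) If $C$ is finite, take $K=\{1\}$. Otherwise $\Gamma$ is non-elementary, as $C$ has infinite index. By \cite{Agol}, $\Gamma$ has a torsion-free compact special subgroup $G$ of finite index. Since $C_1=C\cap G$ is quasiconvex and has infinite index in $G$, there is $g\in G\setminus\{1\}$ such that $\langle C_1,g\rangle=C_1*\langle g\rangle$ is quasiconvex \cite{Arzhantseva}. Quasiconvex subgroups of $G$ are virtual retracts \cite{HW}. The index two subgroup $C_1*gC_1g^{-1}*\langle g^2\rangle$ of $C_1*\langle g\rangle$ retracts onto $C_1*gC_1g^{-1}$, so Lemma \ref{lem:retract} applies.

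Finally, let $\Gamma$ be the fundamental group of a manifold as in the statement. It is torsion-free and residually finite, and it splits as an HNN extension over the stabilizer $C$ of a hyperplane of $\bH^n$ whose distinct translates are disjoint. The group $C$ is quasiconvex. It is malnormal, because the axis of a non-trivial element of $C\cap gCg^{-1}$ lies both in the hyperplane and in its translate by $g$. Hence $\Gamma$ is hyperbolic relative to $C$ \cite[Theorem 7.11]{Bowditch}, and $C$ is hyperbolically embedded \cite[Proposition 2.4]{DGO}. So (a) applies.
\end{proof}

\end{document}
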